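\documentclass[10pt,a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}\newcommand{\pa}{\partial}\newcommand{\im}{{\rm i}}\newcommand{\di}{{\rm d}}
\newcommand{\tth}{\mathtt h}\newcommand{\tH}{\mathtt H}\newcommand{\tB}{\mathtt B}
\newcommand{\bH}{\mathbf H}\newcommand{\bO}{\mathbf\Omega}\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
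\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\Id}{{\rm Id}}\newcommand{\Op}{{\rm Op}}\newcommand{\Ops}{{\rm OP}S}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Chaotic water waves\\ over a periodic bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We construct time chaotic solutions of the space periodic water waves equations. We consider a bidimensional irrotational stream, with gravity and surface tension, over a fixed and slightly corrugated bottom, without dissipation or time dependent forcing. For every Bond number below $1/3$, every smooth bottom profile with a nonzero fundamental harmonic, and suitable wavelengths and stream speeds, the equations have compact invariant sets of {\it positive topological entropy}. These sets consist of small $C^\infty$ solutions, defined for all times, which follow a subshift on two symbols of almost full entropy. They exist on a Borel set of energy levels of asymptotically full measure in an interval.

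\tableofcontents

\section{Introduction and main result}

Waves on the surface of water often move irregularly. Since the 1980s deterministic chaos has been found in many models of them with a few Fourier modes \cite{Ho,Zu,SMT,TM}. The rigorous theory of the full equations has instead described regular motions. For space periodic waves dispersion gives no decay, and global solutions are hard to come by. Small divisor techniques have produced time periodic \cite{IPT,AB} and quasi-periodic \cite{BM,BBHM} standing waves and, starting with Berti, Franzoi and Maspero \cite{BFM}, quasi-periodic traveling waves \cite{BFM2,FG,FMT}.

Chaotic solutions raise a difficulty of another kind. In the full equations, a horseshoe of a truncated model is coupled to infinitely many undamped oscillators. It drives them with a signal that has continuous spectrum, so no condition on their frequencies keeps them from absorbing energy. Since the equations are quasi-linear, one must nevertheless control a high Sobolev norm for infinite time.

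We overcome this by imposing the non-resonance conditions also on the {\it symbolic sequences}. At each scale of an iteration we discard most sequences, but at a summable cost in entropy. To our knowledge the result, Theorem \ref{thm:main}, is the first proof of chaos in time for the water waves equations.

\paragraph{The water waves equations.}
An incompressible, inviscid and irrotational fluid occupies the region
$$
\cD_\eta:=\{(x,y):\ -\tth+\zeta(x)<y<\eta(t,x)\},\qquad x\in\R/(2\pi k^{-1}\Z),
$$
where the bottom $\zeta$ is given. The fluid streams to the left with speed $c$. This means that the velocity potential $\Phi$ is harmonic, $\Phi+cx$ is periodic, and
$$
\Phi(t,x,\eta(t,x))=\psi(t,x)-cx,\qquad \pa_{\vec n}\Phi=0\ \text{ on the bottom}.
$$
The flux through the surface is $\cN:=(\Phi_y-\eta_x\Phi_x)|_{y=\eta}=G(\eta)\psi+n(\eta)$, where $G(\eta)$ is the Dirichlet-Neumann operator and $n(\eta)$ is the flux for $\psi=0$. With gravity $g$ and surface tension $\kappa$, the equations are
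\begin{equation}\label{ww}
\begin{cases}
\eta_t=\cN,\\[1mm]
\displaystyle\psi_t=-g\eta+\kappa\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)_x-\frac{(\psi_x-c)^2}{2}+\frac{(\cN+\eta_x(\psi_x-c))^2}{2(1+\eta_x^2)}.
\end{cases}
\end{equation}
Here $\eta$ has zero average and $\psi$ is taken modulo constants. As in \cite{Za,CS}, this is the autonomous Hamiltonian system $\eta_t=\nabla_\psi H$, $\psi_t=-\nabla_\eta H$ generated by the energy
\begin{equation}\label{ham}
H(\eta,\psi):=\frac12\iint_{\cD_\eta}|\nabla\Phi|^2\,\di x\,\di y+\int\Big(\frac g2\eta^2+\kappa\sqrt{1+\eta_x^2}\Big)\di x .
\end{equation}

\paragraph{Linear water waves.}
For $\zeta=0$, the frequencies of small oscillations about the uniform stream are
$$
\Omega(jk)-cjk,\quad j\in\Z\setminus\{0\},\qquad \Omega(\xi):=\sqrt{(g+\kappa\xi^2)\,\xi\tanh(\tth\xi)} .
$$
If $0<\kappa<g\tth^2/3$, there is exactly one $k_*>0$ with $\Omega(2k_*)=2\Omega(k_*)$, see Lemma \ref{lem:wilton}. This is the resonance of Wilton \cite{Wi}. Given a small $\e>0$, a number $\mu>0$ and a function $\beta$ on $\T:=\R/2\pi\Z$, we define $k$ near $k_*$, the speed and the bottom by
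\begin{equation}\label{param}
\Omega(2k)-2\Omega(k)=2\e,\qquad c=\Omega(k)/k,\qquad \zeta(x)=\mu\e^2\beta(kx).
\end{equation}
The modes $j=1,2$ then have frequencies $0$ and $2\e$.

\paragraph{Main result.}
A {\it subshift} is a closed, shift invariant subset of $\{0,1\}^\Z$. Its entropy is the exponential growth rate of the number of its words of length $l$. We write $\widehat\eta_1(t)$ for the Fourier coefficient of $e^{\im kx}$ in $\eta(t,\cdot)$.

\begin{thm}\label{thm:main}{\bf (Chaotic gravity-capillary water waves)}
Let $g,\tth,\kappa>0$ with $\kappa<g\tth^2/3$. Let $\beta\in C^\infty(\T,\R)$ have zero average and satisfy $\int_\T\beta e^{\im x}\di x\neq0$, and let $\bar s\geq0$. For every sufficiently small $\mu>0$ there are $\e_0,C,c_*>0$ and $e_1<e_2$ such that, for every $\e\in(0,\e_0)$, system \eqref{ww}, \eqref{param} has the following property. There is a Borel set $\cG_\e\subset[e_1,e_2]$ with $|\cG_\e|\geq e_2-e_1-C\e$ such that, for each $e\in\cG_\e$:
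\begin{enumerate}
\item The energy level $\{H=H(0,0)+\e^3e\}$ contains a set $\cK$, compact in $C^\infty\times C^\infty$, whose points generate solutions which exist and stay in $\cK$ for all $t\in\R$. They satisfy $\|(\eta,\psi)(t)\|_{H^{\bar s}}\leq C\e$, and the topological entropy of the flow satisfies
$$
h_{\rm top}(\cK)\geq \e/C>0 .
$$
\item There is a subshift $\Sigma$ of entropy at least $(1-3\sqrt\e)\log2$ such that, for every $\sigma\in\Sigma$, there are a solution in $\cK$ and times $(t_j)_{j\in\Z}$ with $C^{-1}\leq\e(t_{j+1}-t_j)\leq C$ and
$$
|\widehat\eta_1(t_j)|\leq c_*\e\ \text{ if }\sigma_j=0,\qquad |\widehat\eta_1(t_j)|\geq3c_*\e\ \text{ if }\sigma_j=1 .
$$
\end{enumerate}
\end{thm}

We add a few remarks on the statement and on the proof.

1) Most of the time these solutions are close to a wave with two crests per period of the bottom. Near each $t_j$ with $\sigma_j=1$, energy passes to the fundamental harmonic and then returns.

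2) By the variational principle, $\cK$ carries an ergodic invariant measure of positive entropy. Almost every solution for this measure is global, smooth, recurrent and not almost periodic.

3) No value of $\e$ is excluded: the small divisors only restrict the energy. The wavelengths, speeds and bottom amplitudes that give positive entropy form a set with nonempty interior, see Remark \ref{rem:open}.

4) The corrugation has size $\mu\e^2$, much less than the waves, but we need it. For $\mu=0$ momentum conservation makes the dynamics of the two slow modes integrable. The flat bottom is not covered by Theorem \ref{thm:main}.

5) {\sc Scheme of the proof.} The two slow modes have a horseshoe (Section \ref{sec:horse}). For the Galerkin truncation at frequency $N$ we construct exponentially many periodic solutions, labelled by words of length $N^2$. The truncated phase space has dimension $O(N)$, so by the pigeonhole principle we can keep almost all the entropy among solutions that pass extremely close to a single point. Their concatenations are approximate solutions of the next truncation. Two estimates allow us to correct them. First, the small eigenvalues of the linearized operator are monotone in the energy, which gives a polynomial bound on its inverse for most energies (Proposition \ref{prop:meas}). Second, any such bound forces the truncation error to be smaller than every power of $1/N$ (Proposition \ref{prop:tail}).

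6) {\sc Comparison with \cite{BFM}.} We do not diagonalize the linearized operator and we need no second order Melnikov conditions. We do use the reduction in decreasing orders of \cite{AB,BM} and \cite[Section 7]{BFM}, but only to construct frequency cut-offs which almost commute with the linearized flow.

\paragraph{Literature.}
We refer to \cite{Be} for a survey of space periodic water waves, and mention three groups of works.

($i$) {\it Chaos in water waves.} Holmes \cite{Ho} applied Melnikov's method to a model of parametrically excited waves, and Zufiria \cite{Zu} studied a three-mode model of gravity waves. Sammarco, Mei and Trulsen \cite{SMT} studied chaos numerically for a resonant current, with an oscillating component, over a sinusoidal bottom. The two-mode equations of the Wilton resonance are classical \cite{McG}. For the full equations, Buffoni, Groves and Toland \cite{BGT} obtained steady waves with a complicated structure in space.

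($ii$) {\it Chaos in Hamiltonian PDEs.} Horseshoes have mostly been obtained in forced equations with damping \cite{HM,BC}; see also \cite{FeG}. Torres de Lizaur \cite{To} embedded finite dimensional chaotic systems in the Euler equation on manifolds of high dimension. Closest to our setting are the works of Giuliani, Guardia, Martin and Pasquali \cite{GGMP} and Baldi, Giuliani, Guardia and Haus \cite{BGGH}. There a horseshoe of a resonant normal form is followed for a long but finite time.

($iii$) {\it Methods.} The concatenation of words at growing scales with a summable loss of entropy goes back to Hahn and Katznelson \cite{HK} and Grillenberger \cite{Gr}. The selection of many orbit segments returning to one small set is used by Katok \cite{Ka}. The eigenvalue variation argument is that of Wegner \cite{We}, in the form used for PDEs by Berti and Bolle \cite{BB}.

\section{Hamiltonian structure and reduction to an energy level}

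{\bf Notation.} We write $A\lesssim_lB$ for $A\leq C(l)B$. Constants may depend on $g,\tth,\kappa,\beta,\mu,\bar s$, but never on $\e$, on the truncation $N$ or on the symbolic sequence. A map between Banach spaces is called {\it smooth} if it is $C^\infty$ and each derivative is bounded on bounded sets.

\begin{lem}\label{lem:wilton}{\bf (Wilton resonance)}
The function $\Omega(2k)-2\Omega(k)$ has a unique zero $k_*>0$, where its derivative is positive. Moreover $\Omega(jk_*)-j\Omega(k_*)\gtrsim|j|^{3/2}$ for $j\in\Z\setminus\{0,1,2\}$.
\end{lem}
\begin{proof}
The phase speed $\mathtt c(k):=\Omega(k)/k$ satisfies $\mathtt c(k)^2=g\tth+\tth(\kappa-g\tth^2/3)k^2+O(k^4)$ as $k\to0$, and $\mathtt c(2k)/\mathtt c(k)\to\sqrt2$ as $k\to\infty$. So $\mathtt c(k_*)=\mathtt c(2k_*)$ for some $k_*$. Since $x\coth x=1+2\sum_{n\geq1}x^2/(x^2+n^2\pi^2)$, the function
$$
\big(\mathtt c(k)^2-\mathtt c(k_*)^2\big)k\coth(\tth k)=g+\kappa k^2-\mathtt c(k_*)^2k\coth(\tth k)
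$$
is strictly convex in $k^2$. It vanishes at $k_*$ and $2k_*$. Hence $\mathtt c'(k_*)<0<\mathtt c'(2k_*)$, and $\mathtt c(k)>\mathtt c(k_*)$ for $k>2k_*$. Every zero of $\mathtt c(2k)-\mathtt c(k)$ thus has positive derivative, which gives uniqueness. The last claim follows because $\Omega(\xi)\sim\sqrt\kappa|\xi|^{3/2}$.
\end{proof}

We multiply all lengths by $k$, so that the period is $2\pi$, and we keep the names $g,\kappa,\tth,c$ for the rescaled constants $kg,k^3\kappa,k\tth,kc$. They are smooth functions of $\e$ near $0$. We set $\Omega_j:=\Omega(jk)$, so that $\Omega_1=c$ and $\Omega_2=2c+2\e$.

\subsection{The vector field and its linearization}

\begin{lem}\label{lem:DN}{\bf (Dirichlet-Neumann)}
There is $s_0\in\N$ such that, for $\|\eta\|_{H^{s_0}}$ and $|\e|$ small and every integer $s\geq0$, the maps $G(\eta)-|D|\in\cL(H^{-s},H^s)$ and $n(\eta)\in H^s$ are smooth in $(\eta,\e)\in H^{2s+s_0}\times\R$. Moreover
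$\|\cN-|D|\psi\|_{H^s}\lesssim_s(1+\|\eta\|_{H^{s+s_0}})(1+\|\psi\|_{H^1})$.
\end{lem}
\begin{proof}
Let $\Gamma_1(x):=x+\im\eta(x)$, $\Gamma_2(x):=x+\im(\zeta(x)-\tth)$ and $F_i:=(\Phi_x-\im\Phi_y)(\Gamma_i)\,\Gamma_i'$. Then $F_1=\psi_x-c-\im\cN$, and $F_2$ is real. The Cauchy and Plemelj formulas for the periodic holomorphic function $\Phi_x-\im\Phi_y$ give
$$
F_i=\cC_{i2}F_2-\cC_{i1}F_1,\qquad \cC_{ij}F(x):=\frac1{2\pi\im}\,{\rm p.v.}\!\int_\T\Gamma_i'(x)\cot\frac{\Gamma_j(x')-\Gamma_i(x)}2\,F(x')\,\di x' .
$$
Let $\mathcal H$ be the Hilbert transform, so that $\mathcal H\pa_x=|D|$. The operators $\cC_{12}$, $\cC_{21}$ and $\cC_{ii}-\im\mathcal H$ have nonsingular kernels. These are smooth functions of $x,x',\e$, of $\eta,\eta_x$, and of divided differences of $\eta$ of order at most two. So they depend smoothly on $\eta\in C^{l+2}$ with values in $C^l(\T^2)$, with norm $\lesssim_l1+\|\eta\|_{C^{l+2}}$.

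The imaginary part of the first equation and the real part of the second read
$$
(\Id+\cT)(\cN,F_2)=(|D|\psi,0)+\cT'(\psi_x-c),
$$
where $\cT,\cT'$ have kernels of this kind. For $\eta=\zeta=0$, expanding the cotangent in a geometric series shows that $\cT$ vanishes on constants, and acts on the $j$-th Fourier mode as an off-diagonal matrix with entries of modulus $e^{-\tth|j|}$. Hence $\|\cT\|_{\cL(L^2)}\leq e^{-\tth/2}$ for small $\eta,\e$. The lemma follows from $(\Id+\cT)^{-1}=\Id-\cT+\cT(\Id+\cT)^{-1}\cT$.
\end{proof}

Let $(V,B):=\nabla\Phi|_{y=\eta}$, that is $B=(\cN+\eta_x(\psi_x-c))/(1+\eta_x^2)$ and $V=\psi_x-c-B\eta_x$. Let $m:=(1+\eta_x^2)^{-3/4}$. A variation $(\hat\eta,\hat\psi)$ changes $\Phi$ by a periodic harmonic function with trace $\hat\omega:=\hat\psi-B\hat\eta$. The linearized equations therefore have their usual form (cf.\ \cite{La}, \cite[Section 7]{BFM})
\begin{equation}\label{lin}
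\hat\eta_t=G\hat\omega-(V\hat\eta)_x,\qquad \hat\psi_t=BG\hat\omega-V\hat\psi_x-(g+BV_x)\hat\eta+\kappa(m^2\hat\eta_x)_x ,
\end{equation}
and the Hessian of $H$ is the quadratic form
\begin{equation}\label{hess}
\int_\T\big(\hat\omega G\hat\omega+2V\hat\eta\hat\psi_x+(g+BV_x)\hat\eta^2+\kappa m^2\hat\eta_x^2\big)\di x .
\end{equation}

\begin{rem}\label{rem:uniq}
Small $C^\infty$ solutions are determined by their initial data. Indeed \eqref{lin} gives $\hat\omega_t+V\hat\omega_x=\kappa(m^2\hat\eta_x)_x-(g+B_t+VB_x)\hat\eta$, so $\mathcal E:=\int(\kappa m^2\hat\eta_x^2+\hat\omega|D|\hat\omega)\di x$ satisfies $|\dot{\mathcal E}|\lesssim\mathcal E$. The difference of two smooth solutions solves \eqref{lin} up to a quadratic error, which is $O(\mathcal E^{1/2})$ in $H^1\times H^{1/2}$ by interpolation. Gronwall's lemma applies.
\end{rem}

As in \cite{BFM}, we introduce the complex coordinates
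$$
Z:=\frac{M(D)^{-1}\eta+\im M(D)\psi}{\sqrt2}=\frac1{\sqrt{2\pi}}\sum_{j\neq0}z_je^{\im jx},\qquad M_j:=\Big(\frac{j\tanh(\tth j)}{g+\kappa j^2}\Big)^{1/4}.
$$
Let $\bH^s$ be the real Hilbert space with norm $\|Z\|_s^2:=2\sum|j|^{2s}|z_j|^2$. Gradients refer to the scalar product $\langle\cdot,\cdot\rangle$ of $\bH^0$. Then \eqref{ww} reads $Z_t=X(Z):=J\nabla H(Z)$, where $J$ is multiplication by $-\im$. Lemma \ref{lem:DN}, formulas \eqref{lin}--\eqref{hess} and the Moser estimates for products and compositions give the following facts, after increasing $s_0$, for $\|Z\|_{s_0}$ and $|\e|$ small.
\begin{itemize}
\item[(X1)] $X$ is smooth from $(Z,\e)\in\bH^{2s+s_0}\times\R$ to $\bH^s$, and $\|X(Z)\|_s\lesssim_s1+\|Z\|_{s+s_0}$.
\item[(X2)] $\nabla^2H$ is smooth from $\bH^{s_0}\times\R$ to the bounded bilinear forms on $\bH^{3/4}$, which corresponds to the energy space $H^1\times H^{1/2}$.
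\item[(X3)] $\di X(Z)=\cA+\cR$, where $\cR$ is bounded in $\cL(\bH^{-s},\bH^s)$ for $Z$ bounded in $\bH^{2s+s_0}$. The operator $\cA$ is obtained by replacing $G$ with $|D|$ in \eqref{lin}. It is built from Fourier multipliers and multiplications by $V,B,m$. On $(\Re Z,\Im Z)$ it acts as a pseudodifferential operator with symbol
\begin{equation}\label{princ}
\sqrt\kappa\,|\xi|^{3/2}\begin{pmatrix}0&1\\-m^2&0\end{pmatrix}\quad\text{modulo }S^1 .
\end{equation}
\end{itemize}

\subsection{Tangential and normal variables}

For a flat bottom, $H$ is the usual water waves Hamiltonian plus $c\int\eta_x\psi\,\di x$ and a constant. Its quadratic and cubic parts are \cite{CS}
$$
H_2=\sum_{j\neq0}(\Omega_j-cj)|z_j|^2,\qquad H_3=\frac12\int_\T\eta\big(\psi_x^2-(G(0)\psi)^2\big)\di x .
$$
We evaluate $H_3$ at $\e=0$ on the modes $j=1,2$. Put $A_j:=M_j|z_j|/\sqrt\pi$, $\phi_j:=jx+\arg z_j$ and $C_j:=j\coth(\tth j)>j$. Since $M_j^2=\tanh(\tth j)/c$, we have $\eta=\sum A_j\cos\phi_j$, $\psi_x=c\sum C_jA_j\cos\phi_j$ and $G(0)\psi=c\sum jA_j\sin\phi_j$. Hence
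$$
H_3=\frac{\pi c^2}4(C_1^2+2C_1C_2-3)A_1^2A_2\cos(2\phi_1-\phi_2)=2\alpha\Re(z_1^2\bar z_2)\qquad\text{with }\alpha>0 .
$$
The potential $\Phi$ minimizes the Dirichlet integral for its given surface trace. So the first variation of $H$ with respect to the bottom is $-\frac12\int\zeta|\nabla\Phi(x,-\tth)|^2\di x$. Its part linear in $Z$ is
$$
c\int_\T\zeta\,\frac1{\cosh(\tth D)}\psi_x\,\di x=2\mu\e^2\Re\sum_{j\neq0}f_jz_j+O(\e^3\|Z\|_0),
$$
where $f_1$ is a positive multiple of $\int_\T\beta e^{\im x}\di x\neq0$. After a translation in $x$ we may assume $f_1>0$. We set $\nu:=\mu\alpha f_1$, $q:=-f_2/(2f_1)$, $b_*:=\mu\alpha\bar f_2/2$, and rescale
\begin{equation}\label{scale}
z_1=\frac\e\alpha\,a,\qquad z_2=\frac\e\alpha\,(b-b_*),\qquad (z_j)_{j\neq0,1,2}=\frac\e\alpha\,w,\qquad w=\e W,\qquad \tau=\e t .
\end{equation}
Then $\pa_\tau(a,b,w)=J\nabla_{(a,b,w)}\tH_\e$, where
\begin{align}
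\tH_\e&:=\alpha^2\e^{-3}\big(H-H(0)\big)+2|b_*|^2=\tH_0(a,b)+\e\tH_1(a,b,W,\e),\label{Heps}\\
\tH_0&:=2|b|^2+2\Re(a^2\bar b)+2\nu\Re(a+qa^2).\label{H0}
\end{align}
By Taylor's formula in $\e$, the function $\tH_1$ is smooth up to $\e=0$, and so are its gradient and Hessian in the spaces of (X1) and (X2). At $\e=0$ it equals $\frac12\langle\bO W,W\rangle$ plus an affine function of $W$, where $\bO:={\rm diag}_{j\neq0,1,2}(\Omega_j-cj)|_{\e=0}$. By Lemma \ref{lem:wilton},
\begin{equation}\label{pos}
\langle\bO W,W\rangle\gtrsim\|W\|_{3/4}^2 .
\end{equation}

\subsection{Isoenergetic reduction}

Write $b=\sqrt I e^{-\im\theta}$, so that $\theta_\tau=\pa_I\tH_\e$. For $|a|\leq1$, $|E-1|\leq1/4$ and $\nu$ small, the equation $\tH_0=E$ is quadratic in $\sqrt I$. It has exactly one positive root, where $\pa_I\tH_0>0$. Let $W$ range in a fixed ball of $\bH^{s_0}$; its radius will be $\tB+1$, see \eqref{tB}. For small $\e$ the implicit function theorem solves $\tH_\e=E$ in the form $I=-K$, where
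$$
K(\theta,u,E)=K_0(\theta,a,E)+\e K_1(\theta,a,W,E,\e),\qquad u:=(a,w)=(a,\e W).
$$
We regard $u$ as an element of $\bH^s$ without the mode $j=2$. The function $K_1$ is smooth in the same sense as $\tH_1$. The function $\rho:=1/\pa_I\tH_\e=-\pa_EK$ lies between two positive constants. Writing $\rho_0:=-\pa_EK_0$, we have $K_1=\rho_0\tH_1$ at $\e=0$, hence
\begin{equation}\label{K1}
\nabla_WK_1|_{\e=0}=\rho_0\,\big(\bO W+\mathtt f(\theta,a,E)\big)
\end{equation}
with $\mathtt f$ smooth with values in every $\bH^s$.

With $\theta$ as the new time we obtain the $2\pi$-periodic system
\begin{equation}\label{red}
\pa_\theta u=F(\theta,u,E):=J\nabla_uK=\big(J\nabla_aK_0+\e J\nabla_aK_1,\ J\nabla_WK_1\big).
\end{equation}
Each solution of \eqref{red} on $\R$ gives a global solution of \eqref{ww} with $\tH_\e=E$, by setting $I=-K$ and $\di t=\e^{-1}\rho\,\di\theta$.

We record three properties of $F$. Let $\mathbf P$ be the projector which removes the mode $j=2$. Then $F=\alpha\e^{-2}\rho\,\mathbf PX(Z)$, and (X1) gives
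\begin{equation}\label{Ftame}
\|F(\theta,u,E)\|_s\lesssim_s\e^{-2}(1+\|u\|_{s+s_0}).
\end{equation}
Differentiating the same formula and using (X3), we find for $W$ bounded in $\bH^{2s+s_0}$
\begin{equation}\label{DF}
\e\,\di_uF=\rho\,\mathbf P\cA\mathbf P+\cR',\qquad\|\cR'\|_{\cL(\bH^{-s},\bH^s)}\lesssim_s1 .
\end{equation}
Indeed the dependence of $b$ and $\rho$ on $u$ only adds finite rank terms, built from $F$, $\pa_EF$ and $\di X(Z)$ applied to the mode $2$. Finally, for $\hat u=(\hat a,\hat w)$,
\begin{equation}\label{HK}
\nabla_u^2K[\hat u,\hat u]=\nabla_a^2(K_0+\e K_1)[\hat a,\hat a]+2\nabla_a\nabla_WK_1[\hat a,\hat w]+\e^{-1}\rho_0\langle\bO\hat w,\hat w\rangle+\mathcal B[\hat w,\hat w],
\end{equation}
where $\mathcal B:=\e^{-1}(\nabla_W^2K_1-\rho_0\bO)$. By \eqref{K1}, all the terms except the third are smooth in $(\theta,a,W,E,\e)$ as forms on $\bH^{3/4}$.

\section{Transversality and twist of the resonant system}\label{sec:horse}

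In this section we study the system obtained at $\e=0$,
\begin{equation}\label{slow}
\pa_\theta a=J\nabla_aK_0(\theta,a,E).
\end{equation}

\begin{lem}\label{lem:hom}{\bf (Transversality and twist)}
For each small $\nu>0$ there is a compact interval $\Lambda_0$, with $1$ in its interior, such that for $E\in\Lambda_0$ system \eqref{slow} has a hyperbolic $2\pi$-periodic solution $a_{\rm per}$ and a transverse homoclinic solution $a_{\rm hom}$ to it. Both are smooth in $E$. They satisfy $|a_{\rm per}|<0.1$, $|a_{\rm hom}|<0.8$, and $|a_{\rm hom}|>0.6$ at a point of $[0,2\pi)$ independent of $E$. Moreover
\begin{equation}\label{twist0}
\frac{\di}{\di E}\,\frac1{2\pi}\int_0^{2\pi}\rho_0(\theta,a_{\rm per}(\theta,E),E)\,\di\theta\geq\frac{\nu^2}2 .
\end{equation}
\end{lem}
\begin{proof}
For $\nu=0$, system \eqref{slow} is autonomous in the variable $\tilde a:=ae^{\im\theta/2}$. Its linearization at $0$, where $I=E/2$, is $\im\pa_\theta\tilde a=\sqrt I\,\bar{\tilde a}-\tilde a/2$. The exponents are $\pm\sqrt{I-1/4}$, so the origin is hyperbolic. The equations of $\tH_0$ for $\nu=0$ are $\im a_\tau=2\bar ab$ and $\im b_\tau=2b+a^2$. At $E=1$ they have the homoclinic solutions
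$$
a_\varphi=\frac{e^{\im(\varphi-\tau)}}{\sqrt2\cosh\tau},\qquad b_\varphi=\frac{1-\im\tanh\tau}2\,e^{2\im(\varphi-\tau)},\qquad\varphi\in\R .
$$
Along them $\theta=2\tau-2\varphi+\arctan\tanh\tau$, so in the variable $\tilde a$ they are the $\theta$-translates of a single orbit. Since $\pa_\nu K_0=2\rho_0\Re(a+qa^2)$ and $\rho_0\,\di\theta=\di\tau$, the Melnikov potential is
$$
\mathcal M(\varphi)=\int_\R2\Re(a_\varphi+qa_\varphi^2)\,\di\tau=\frac{\sqrt2\,\pi}{\cosh(\pi/2)}\cos\varphi+\Re(q'e^{2\im\varphi})
$$
for some $q'\in\mathbb C$. The derivative $\mathcal M'$ changes sign at least twice on $\T$, and has at most four zeros counted with multiplicity. So it has a simple zero.

By Melnikov's theorem \cite[Section 4.5]{GH}, \cite{Pa}, a simple zero $\varphi$ of $\mathcal M'$ yields, for small $\nu\neq0$, a transverse homoclinic solution $O(\nu)$-close to $a_\varphi$, asymptotic to the continuation $a_{\rm per}=O(\nu)$ of the origin. Both persist, smoothly, for $E$ near $1$. A translation by a multiple of $2\pi$ gives the stated bounds.

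To first order in $\nu$ we have $\im\pa_\theta a_{\rm per}=\sqrt Ie^{-\im\theta}\bar a_{\rm per}+\nu/2$ with $I=E/2$. Therefore
$$
a_{\rm per}=-\nu\Big(\frac1{2I}+\frac{e^{-\im\theta}}{2\sqrt I}\Big)+O(\nu^2).
$$
Since $1/\rho_0=2+\Re(a^2e^{\im\theta})/\sqrt I$, the average of $\rho_0$ along $a_{\rm per}$ is $\frac12-\frac{\nu^2}{2E^2}+O(\nu^3)$. This expansion holds in $C^1$ with respect to $E$, which gives \eqref{twist0}.
\end{proof}

\begin{rem}\label{rem:open}
From now on $\mu$ is fixed, and we use no further information on $\tH_0$. The conclusions of Lemma \ref{lem:hom}, with a smaller constant in \eqref{twist0}, are stable under small perturbations of $\tH_0$. So the proof applies, with uniform constants, if $\mu$ varies slightly and $c$ is changed by a sufficiently small multiple of $\e$.
\end{rem}

For $u=(a,\e W)$ defined on $\R\times\Lambda$, where $\Lambda\subset\Lambda_0$ is an interval, we set
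$$
|u|_l:=\max_{i+j\leq l}\ \sup_{\R\times\Lambda}\big(|\pa_\theta^i\pa_E^ja|+\|\pa_\theta^i\pa_E^jW\|_l\big),\qquad |a|_l:=|(a,0)|_l .
$$
Fix $\chi\in C_c^\infty((-\frac13,\frac13),[0,1])$ equal to $1$ near $0$. For a large $L\in4\pi\N$ and $\sigma\in\{0,1\}^\Z$, define
$$
\fa_\sigma(\theta):=a_{\rm per}(\theta)+\sum_{j\in\Z}\sigma_j\,\chi\Big(\frac{\theta}L-j-\frac12\Big)\,(a_{\rm hom}-a_{\rm per})\Big(\theta-jL-\frac L2\Big).
$$
On $[jL,(j+1)L]$ this function depends only on $\sigma_j$, $\theta-jL$ and $E$. For a fixed $\theta_*\in(0,L)$ we have
\begin{equation}\label{read}
|\fa_\sigma(jL+\theta_*)|<0.1\ \text{ if }\sigma_j=0,\qquad|\fa_\sigma(jL+\theta_*)|>0.6\ \text{ if }\sigma_j=1 .
\end{equation}
We identify a word $\sigma\in\{0,1\}^T$ with its periodic extension.

\begin{prop}\label{prop:horse}{\bf (Horseshoe)}
There are $\delta\in(0,0.01)$ and $L\in4\pi\N$ such that the following holds, uniformly in $\sigma$ and $E$, for every $a$ with $|a-\fa_\sigma|_1\leq3\delta$.
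\begin{enumerate}
\item The operator $\pa_\theta-J\nabla_a^2K_0(\theta,a,E)$ has a bounded inverse on $L^\infty(\R)$. If $\sigma$ has period $T\geq2$ and $a$ has period $TL$, it also has a bounded inverse on $L^2(\R/TL\Z)$, uniformly in $T$.
\item The average of $\frac{\di}{\di E}\rho_0(\theta,a(\theta,E),E)$ over any $\theta$-interval of length $L$ is at least $\nu^2/4$.
\end{enumerate}
Moreover \eqref{slow} has a solution $a_\sigma$ on $\R\times\Lambda_0$ with $|a_\sigma-\fa_\sigma|_1\leq\delta$ and $|a_\sigma|_l\lesssim_l1$. It is $TL$-periodic if $\sigma$ is $T$-periodic.
\end{prop}
\begin{proof}
By hyperbolicity and transversality, the linearizations of \eqref{slow} along $a_{\rm per}$ and $a_{\rm hom}$ have exponential dichotomies on $\R$, see \cite{Pa}. They are therefore invertible on $L^\infty(\R)$ and $L^2(\R)$. Let $D_j$ be the first one if $\sigma_j=0$, and the second one translated by $jL+L/2$ if $\sigma_j=1$. Take $\chi_j(\theta)=\chi_*(\theta/L-j)$ with $\chi_*\in C_c^\infty(-\frac16,\frac76)$ and $\sum\chi_j^2=1$.

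The function $a_{\rm hom}-a_{\rm per}$ decays exponentially, with all its derivatives. So on the support of $\chi_j$ our operator differs from $D_j$ by $O(\delta+1/L)$. Hence $\sum\chi_jD_j^{-1}\chi_j$ is a left and right inverse up to $O(\delta+1/L)$; in the periodic case we sum over $j$ modulo $T$. This proves item 1, with a bound independent of large $L$.

The average in item 2 differs from the left side of \eqref{twist0} by $O(\delta+1/L)$. Finally, $\fa_\sigma$ solves \eqref{slow} up to an error which is exponentially small in $L$, together with its derivatives. Item 1 and the contraction principle give a locally unique solution $a_\sigma$, and differentiating the equation gives its bounds. We choose first $\delta$ small, then $L$ large.
\end{proof}

Let $W_\sigma:=-\bO^{-1}\mathtt f(\theta,a_\sigma,E)$, with $\mathtt f$ as in \eqref{K1}.

\begin{lem}\label{lem:formal}{\bf (Approximate solutions)}
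For every $A\in\N$ and every $\sigma$ there is a function $u_\sigma^A$ on $\R\times\Lambda_0$, which is $TL$-periodic if $\sigma$ is $T$-periodic, such that for small $\e$
$$
|u_\sigma^A-(a_\sigma,\e W_\sigma)|_l\lesssim_{A,l}\e\quad\forall\, l,\qquad\sup\|\pa_\theta u_\sigma^A-F(\theta,u_\sigma^A,E)\|_0\lesssim_A\e^A .
$$
\end{lem}
\begin{proof}
Insert $a=\sum_{i\leq A}\e^ia^{(i)}$ and $W=\sum_{i\leq A}\e^iW^{(i)}$ in \eqref{red}, whose second component is $\e\pa_\theta W=J\nabla_WK_1$. The order zero is solved by $(a_\sigma,W_\sigma)$. At order $i\geq1$, the first component prescribes $(\pa_\theta-J\nabla_a^2K_0(\theta,a_\sigma,E))a^{(i)}$ in terms of lower orders. By \eqref{K1}, the second prescribes $\rho_0\bO W^{(i)}$ in terms of $a^{(i)}$ and lower orders. By Proposition \ref{prop:horse} and \eqref{pos}, these equations have unique bounded solutions. All their derivatives are bounded in every $\bH^s$, uniformly in $\sigma$. Taylor's formula bounds the error.
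\end{proof}

\section{Iterative theorem and measure estimates}

Let $\Pi_R$ be the projector on the modes $|j|\leq R$, and $\Pi_R^\perp:=\Id-\Pi_R$. Let $V_N$ be the range of $\Pi_N\mathbf P$, with the norm $\|\cdot\|_0$. Its real dimension is at most $4N$. We consider the Galerkin system and its linearization,
\begin{equation}\label{gal}
\pa_\theta u=\Pi_NF(\theta,u,E),\quad u\in V_N,\qquad\qquad\cL_N(u):=\pa_\theta-\Pi_N\di_uF(\theta,u,E)|_{V_N}.
\end{equation}
A {\it scale} is an integer $N\geq1/\e$. To each scale we attach
\begin{equation}\label{scales}
T:=N^2,\qquad\lambda:=N^p,\qquad\text{where }p:=60(s_0+1).
\end{equation}
We denote by $\|\cL_N(u)^{-1}\|$ the norm of the inverse on continuous $TL$-periodic functions, with the sup norm. Since $\e^{-1}\|u\|_{s_0}\leq\lambda^{1/60}\|u\|_0$ on $V_N$, the restriction of $F$ to $u\in V_N$, with values in $\bH^0$, satisfies
\begin{equation}\label{Fder}
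\|\di^l_{(\theta,u,E)}F\|\lesssim_l\lambda^{l/60},\qquad l\geq0 .
\end{equation}
In Proposition \ref{prop:cut} we shall fix an integer $r\geq\max\{4p,\bar s+1\}$, depending only on $p$ and $\bar s$. We set
\begin{equation}\label{tB}
\tB:=1+\sup_\sigma|(a_\sigma,\e W_\sigma)|_r ,
\end{equation}
which does not depend on $\e$.

\begin{defn}\label{def:adm}{\bf (Admissible family)}
Let $N$ be a scale and $\sigma\in\{0,1\}^T$. A $C^\infty$ map $u=(a,\e W):(\R/TL\Z)\times\Lambda\to V_N$ is {\it admissible for $\sigma$, with margin} $\mathtt m\geq0$, if
$$
|a-\fa_\sigma|_1\leq3\delta-\mathtt m,\qquad|u|_r\leq\tB-\mathtt m .
$$
\end{defn}

\subsection{Periodic solutions of the Galerkin systems}

\begin{thm}\label{thm:iter}{\bf (Iteration)}
Let $N_0:=\lceil1/\e\rceil$, $N_{n+1}:=N_n^6$ and $T_n:=N_n^2$. For small $\e$ there is a Borel set $\cG\subset\Lambda_0$, with $|\Lambda_0\setminus\cG|\lesssim\e$, such that for all $E\in\cG$ and $n\geq0$ there is a set of words $\Sigma_n\subset\{0,1\}^{T_n}$ with the following properties.
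\begin{enumerate}
\item $\log_2\#\Sigma_n\geq(1-3\sqrt\e)T_n$.
\item For each $\sigma\in\Sigma_n$, system \eqref{gal} with $N=N_n$ has a $T_nL$-periodic solution $u_{n,\sigma}=(a,\e W)$ with $|a-\fa_\sigma|\leq3\delta$ and $\|W\|_r\leq\tB$ for all $\theta$.
\item For each $l$, the functions $u_{n,\sigma}$ are bounded in $C^l_b(\R,\bH^l)$, uniformly in $n$ and $\sigma$.
\end{enumerate}
\end{thm}

The bounds in item 3 may depend on $\e$. The theorem is proved in Section \ref{sec:proof}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $E\in\cG$. Let $\mathcal Y$ be the set of all limits in $\{0,1\}^\Z\times C^\infty_{\rm loc}(\R\times\T)$, along sequences with $n\to\infty$, of the pairs
$$
\big(\sigma_{\cdot+i},\ u_{n,\sigma}(\cdot+iL)\big),\qquad\sigma\in\Sigma_n,\ i\in\Z .
$$
By item 3 every such sequence has a convergent subsequence. The set $\mathcal Y$ is compact and invariant under the shift. If $(\sigma,u)\in\mathcal Y$, then $u$ solves \eqref{red} on $\R$ and obeys the bounds of item 2. The projection $\Sigma$ of $\mathcal Y$ on the first factor is a subshift.

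Fix $l\in\N$, and let $P_n$ be the set of words of length $l$ which occur in the periodic sequences of $\Sigma_n$. Then $\#\Sigma_n\leq(\#P_n)^{\lceil T_n/l\rceil}$. Along a subsequence $P_n$ is a fixed set, which by item 1 has at least $2^{(1-3\sqrt\e)l}$ elements. By compactness each of them occurs in $\Sigma$. So $\Sigma$ has entropy at least $(1-3\sqrt\e)\log2$.

Each $(\sigma,u)\in\mathcal Y$ gives a global smooth solution of \eqref{ww}, with $t(\theta)=\e^{-1}\int_0^\theta\rho$ and $\|Z\|_r\lesssim\e$. Let $\cK$ be the union of these orbits. It is a continuous image of $\mathcal Y\times[0,L]$, hence compact. By Remark \ref{rem:uniq} and compactness, the solutions define a continuous flow on $\cK$.

Put $t_j:=t(jL+\theta_*)$. By \eqref{scale}, $|\widehat\eta_1|$ is a fixed multiple of $\e(|a|+O(\e))$. By \eqref{read}, at time $t_j$ we have $|a|<0.13$ if $\sigma_j=0$ and $|a|>0.57$ if $\sigma_j=1$. This proves item 2 of Theorem \ref{thm:main}.

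Now take two of these solutions, and suppose that their coordinates $(a,b)$ stay within a distance $\delta'$ for $0\leq t\leq\e^{-1}lL\sup\rho$. Since $|b|$ is bounded below, their angles $\theta(t)$, which start from $0$, differ by $O(\delta')$. Since $\pa_\theta a$ is bounded, the two functions $a(\theta)$ differ by $O(\delta')$ on $[0,lL]$. For a small fixed $\delta'$, the symbols $\sigma_0,\dots,\sigma_{l-1}$ of the two solutions then coincide. So there are at least $2^{(1-3\sqrt\e)l}$ orbits which are $\delta'$-separated within a time $O(l/\e)$. Letting $l\to\infty$ gives $h_{\rm top}(\cK)\gtrsim\e$.

In the original units, \eqref{Heps} gives $e=k^{-4}\alpha^{-2}(E-2|b_*|^2)$. As $k=k_*+O(\e)$, the bound on $|\Lambda_0\setminus\cG|$ gives the one on $|\cG_\e|$.
\end{proof}

\subsection{Measure estimates}

\begin{prop}\label{prop:meas}{\bf (Resonant energies)}
Let $\e$ be small, let $N$ be a scale, and let $u$ be admissible on an interval $\Lambda$ with $|\Lambda|\leq\e$. Then $\|\cL_N(u)^{-1}\|\leq\lambda/2$ for all $E\in\Lambda$ outside at most $N^6$ intervals, each of length at most $2N^4/\lambda$.
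\end{prop}
\begin{proof}
We have $\cL_N(u)=JS$, where $S:=J^{-1}\pa_\theta-\mathbf A(\theta,E)$ and $\mathbf A$ is the restriction to $V_N$ of the Hessian \eqref{HK} along $u$. The operator $S$ is self-adjoint on $L^2(\R/TL\Z,V_N)$, and $\|\mathbf A\|\lesssim\e^{-1}N^{3/2}\leq N^{5/2}$.

{\sc Step 1: reparametrization of time.} We first turn the averaged twist into a pointwise one. Let $\varrho(\theta,E):=\rho_0(\theta,a(\theta,E),E)$. Fix $E_0\in\Lambda$ and set
$$
\phi(\theta,E):=\theta+(E-E_0)\gamma(\theta),\qquad\gamma(\theta):=\frac1{L\varrho(\theta,E_0)}\int_0^L(L-s)\,\pa_E\varrho(\theta+s,E_0)\,\di s .
$$
Then $\phi(\cdot,E)$ is a diffeomorphism of $\R/TL\Z$, with $\phi_\theta=1+O(\e)$. The function $\tilde\varrho:=\phi_\theta\,\varrho(\phi,E)$ is bounded in $C^2$. At $E=E_0$, Proposition \ref{prop:horse}-2 gives
$$
\pa_E\tilde\varrho=\pa_E\varrho+\pa_\theta(\gamma\varrho)=\frac1L\int_0^L\pa_E\varrho(\theta+s,E_0)\,\di s\geq\frac{\nu^2}4 .
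$$
Hence $\pa_E\tilde\varrho\geq\nu^2/8$ on $\R\times\Lambda$. Let $\tilde{\mathbf A}:=\phi_\theta\,\mathbf A(\phi,E)$ and $\tilde S:=J^{-1}\pa_\theta-\tilde{\mathbf A}$. This operator is self-adjoint, and $\tilde S(v\circ\phi)=\phi_\theta\,(Sv)\circ\phi$. By \eqref{HK}, \eqref{pos} and $|u|_r\leq\tB$,
\begin{equation}\label{mono}
\pa_E\tilde{\mathbf A}[\hat u,\hat u]\geq\frac1{C\e}\|\hat w\|_{3/4}^2-C\big(|\hat a|^2+\|\hat w\|_{3/4}^2\big).
\end{equation}

{\sc Step 2: monotonicity of the small eigenvalues.} Let $\tilde S\hat u=\varsigma\hat u$ with $\|\hat u\|_{L^2}=1$. Undo the change of time and take the $a$-component of this equation. Proposition \ref{prop:horse}-1 and \eqref{HK} give
$$
\|\hat a\|_{L^2}\lesssim(|\varsigma|+\e)\|\hat a\|_{L^2}+\|\hat w\|_{L^2(\bH^{3/4})}.
$$
So there is a constant $\varsigma_0>0$ such that $|\varsigma|\leq\varsigma_0$ implies $\|\hat a\|_{L^2}\lesssim\|\hat w\|_{L^2(\bH^{3/4})}$. By \eqref{mono}, such eigenfunctions satisfy $(\pa_E\tilde S\,\hat u,\hat u)_{L^2}\leq-1$ for small $\e$.

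The operator $J^{-1}\pa_\theta$ has spectrum $\frac{2\pi}{TL}\Z$, with multiplicity $\dim V_N\leq4N$. The ordered eigenvalues $\varsigma_i(E)$, $i\in\Z$, of $\tilde S$ are Lipschitz in $E$, and differ from those of $J^{-1}\pa_\theta$ by $O(N^{5/2})$. Hence at most $CTN^{7/2}\leq N^6$ of them ever enter $[-\varsigma_0,\varsigma_0]$. For almost every $E$, the derivative $\varsigma_i'(E)$ equals $(\pa_E\tilde S\,\hat u,\hat u)_{L^2}$ for a normalized eigenfunction $\hat u$. So $\varsigma_i'\leq-1$ whenever $|\varsigma_i|\leq\varsigma_0$. Each set $\{|\varsigma_i|\leq N^4/\lambda\}$ is therefore an interval of length at most $2N^4/\lambda$. Outside these intervals $\|S^{-1}\|_{\cL(L^2)}\lesssim\lambda N^{-4}$.

{\sc Step 3: the sup norm.} For such $E$ let $\cL_N(u)v=f$. Since $\|f\|_{L^2}\lesssim N\|f\|_{L^\infty}$, we get
$$
\|v\|_{L^\infty}\lesssim\|v\|_{L^2}+\|\pa_\theta v\|_{L^2}\lesssim N^{5/2}\|v\|_{L^2}+\|f\|_{L^2}\lesssim\lambda N^{-1/2}\|f\|_{L^\infty}.
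$$
As $N\geq1/\e$ is large, the claim follows.
\end{proof}

\section{The linearized operator at high frequencies}

We show that a periodic solution of \eqref{gal} with $\|\cL_N(u)^{-1}\|\leq\lambda$ almost solves the full equation. We use the standard calculus of pseudodifferential operators on $\T$, including its semiclassical version \cite{Zw}. Set $M:=2p+4$.

\subsection{Almost commuting cut-offs}

\begin{prop}\label{prop:cut}{\bf (Cut-offs)}
If $r$ is large enough, depending only on $p$, and $\e$ is small, the following holds. Let $u$ be admissible, and fix $E$ and $R\geq10$. There is a $C^\infty$, $TL$-periodic family $Q(\theta)$ of real-linear operators such that
\begin{gather}
Q=\Pi_R^\perp Q\Pi_R^\perp,\qquad\Id-Q=\Pi_{10R}(\Id-Q)\Pi_{10R},\qquad\|Q\|_{\cL(\bH^0)}\lesssim1,\label{Q1}\\
\big\|\pa_\theta Q-[\di_uF(\theta,u,E),Q]\big\|_{\cL(\bH^0)}\lesssim\e^{-1}R^{-M}.\label{Q2}
\end{gather}
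\end{prop}
\begin{proof}
In view of \eqref{DF}, we consider $\cD:=\e\pa_\theta-\rho\cA$, acting on $\mathbb C^2$-valued functions on $\T$. We perform a number of symbolic operations that depends only on $M$. Each is local in $\theta$ and involves finitely many derivatives of the coefficients. So periodicity is preserved, and all the bounds we need follow from $|u|_r\leq\tB$ for some $r$ depending only on $p$. They are uniform in $\theta$, $\e$ and $R$. This fixes $r$.

{\sc Step 1: the highest order.} We conjugate with the multiplication by $\big(\begin{smallmatrix}1&1\\ \im m&-\im m\end{smallmatrix}\big)$, which diagonalizes \eqref{princ}. We then take as space variable the arc length of the surface, normalized to total length $2\pi$. This diffeomorphism has derivative $1+O(\e^2)$. Since $m=(1+\eta_x^2)^{-3/4}$, the operator becomes
$$
\e\pa_\theta-\im\,m_0(\theta)|D|^{3/2}\,{\rm diag}(1,-1)\quad\text{modulo }\Ops^1,
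$$
where $m_0:=\rho\sqrt\kappa\big(\frac1{2\pi}\int_\T\sqrt{1+\eta_x^2}\,\di x\big)^{-3/2}$ is bounded below and independent of $x$.

{\sc Step 2: block diagonalization.} Suppose that the off-diagonal part has order $n\leq1$. Dividing its entries by $\pm2\im m_0|\xi|^{3/2}$, we find an off-diagonal $Y\in\Ops^{n-3/2}$ such that conjugation by $e^Y$ cancels it to leading order. The new terms have order at most $\max\{n-\frac12,2n-\frac32\}=n-\frac12$. After finitely many steps the operator is diagonal modulo $\Ops^{-M}$.

{\sc Step 3: the lower orders.} Each diagonal entry has the form
\begin{equation}\label{scalar}
\cD_\pm=\e\pa_\theta\mp\im\,m_0|D|^{3/2}-\Op(d(\theta,\xi))-\Op(e(\theta,x,\xi)),\qquad d\in S^1,\ e\in S^n,\ n\leq1 .
\end{equation}
For a scalar $Y(\theta)\in\Ops^{1/2}$, the map ${\rm ad}_Y=[Y,\cdot]$ lowers orders by $1/2$ and sends $\e\pa_\theta$ to $-\e\pa_\theta Y$. Put $\cT_Y:=\sum_{i=0}^{2M+8}{\rm ad}_Y^i/i!$. The identities
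$$
\cT_Y[U,U']=[\cT_YU,\cT_YU'],\qquad\cT_{-Y}\cT_YU=U
$$
hold up to terms containing more than $2M+8$ commutators with $Y$. So they hold modulo $\Ops^{-M-2}$ when $U,U'$ are of the form \eqref{scalar} or belong to $\Ops^0$.

Choose $Y=\Op(y)$, with $y\in S^{n-1/2}$, such that
$$
\pm\tfrac32m_0\,{\rm sign}(\xi)|\xi|^{1/2}\pa_xy=e-\langle e\rangle_x\qquad\text{for }|\xi|\geq1 .
$$
Then $\cT_Y\cD_\pm$ has the form \eqref{scalar}, with $d+\langle e\rangle_x$ in place of $d$ and $n-\frac12$ in place of $n$. After finitely many steps, $\cT_{Y_l}\cdots\cT_{Y_1}\cD_\pm$ is independent of $x$ modulo $\Ops^{-M}$. Let $\chi_0\in C_c^\infty(-5,5)$ be even and equal to $1$ on $[-4,4]$, and set
$$
P_\pm:=\cT_{-Y_1}\cdots\cT_{-Y_l}\,\chi_0(D/R).
$$
The multiplier $\chi_0(D/R)$ is bounded in $\Ops^0$ and commutes with $x$-independent operators. So $P_\pm$ is bounded in $\Ops^0$, and $[\cD_\pm,P_\pm]$ is bounded in $\Ops^{-M}$.

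{\sc Step 4: conclusion.} Undo Steps 2 and 1 on ${\rm diag}(P_+,P_-)$, and average the result with its complex conjugate. As $\cD$ is real, we obtain a real operator $P$, bounded in $\Ops^0$, with $[\cD,P]$ bounded in $\Ops^{-M}$.

Before the change of the space variable, $P$ is the scalar operator $\chi_0(D/R)$ plus terms which contain a commutator with it. The symbolic expansions of these terms involve only derivatives of $\chi_0(\xi/R)$, so they are supported in $4R\leq|\xi|\leq5R$. The change of variable multiplies frequencies by $1+O(\e^2)$. Thus, in the semiclassical calculus with parameter $1/R$, the operator $P$ is microlocally the identity for $|\xi|\leq2R$ and zero for $|\xi|\geq8R$. It follows that
$$
(\Id-P)\Pi_R,\qquad\Pi_R(\Id-P),\qquad P\Pi_{10R}^\perp,\qquad\Pi_{10R}^\perp P
$$
and their $\theta$-derivatives are bounded in $\cL(H^{-M},H^M)$, uniformly in $R$. Define
$$
Q:=\Pi_R^\perp(\Id-\Pi_{10R}P\Pi_{10R})\Pi_R^\perp .
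$$
Then \eqref{Q1} holds, $Q$ commutes with $\mathbf P$, and $Q-(\Id-P)$ and its $\theta$-derivative are bounded in $\cL(H^{-M},H^M)$. By \eqref{DF}, the operator $\cC:=\e\pa_\theta Q-[\e\,\di_uF,Q]$ is therefore bounded from $\bH^{-M}$ to $\bH^0$ and from $\bH^0$ to $\bH^M$. By \eqref{Q1} we have $\Pi_R\cC\Pi_R=0$. Hence $\|\cC\|\leq\|\Pi_R^\perp\cC\|+\|\cC\Pi_R^\perp\|\lesssim R^{-M}$ in $\cL(\bH^0)$.
\end{proof}

\subsection{The truncation error}

\begin{prop}\label{prop:tail}{\bf (Truncation error)}
Let $u$ be admissible at scale $N$. Suppose that, at some energy $E$, it solves \eqref{gal} and satisfies $\|\cL_N(u)^{-1}\|\leq\lambda$. Then, for every $A\in\N$,
$$
\sup_\theta\|\Pi_N^\perp F(\theta,u,E)\|_0\lesssim_AN^{-A}.
$$
\end{prop}
\begin{proof}
Since $F$ is bounded, we may assume that $N$ is large in terms of $A$. We omit $\theta,E$ from the notation. Let $\mathtt t(R):=\sup_\theta\|\Pi_R^\perp u\|_0$, so that $\mathtt t(R)\lesssim R^{-r}$. Take $R'\geq N^{1/2}$ and $R:=N^{1/(8A)}R'$ with $10R\leq N$. Split $u=u_<+u_>$, where $u_<:=\Pi_{R'}u$. By \eqref{Fder},
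$$
F(u)=F(u_<)+\di_uF(u)u_>+\mathtt r,\qquad\|\mathtt r\|_0\lesssim\lambda^{1/30}\mathtt t(R')^2 .
$$
Let $Q$ be given by Proposition \ref{prop:cut}. By \eqref{Q1}, $Q$ commutes with $\Pi_N$, and both $Q$ and $\pa_\theta Q$ annihilate $u_<$. Using \eqref{gal} we obtain
$$
\cL_N(u)(Qu)=\Pi_N\Big\{\big(\pa_\theta Q-[\di_uF(u),Q]\big)u_>+QF(u_<)+Q\mathtt r\Big\}.
$$
By \eqref{Ftame}, for every $s$,
\begin{equation}\label{lowhigh}
\|\Pi_R^\perp F(u_<)\|_0\lesssim_sN^2R^{-s}(R')^{s+s_0}\leq N^{2+s_0}(R'/R)^s .
\end{equation}
Moreover $\Pi_{10R}^\perp u=\Pi_{10R}^\perp Qu$. We invert $\cL_N(u)$, use \eqref{Q2}, and take $s$ large in terms of $A$. This gives
$$
\mathtt t(10R)\lesssim_A\lambda\big(NR^{-M}+\lambda^{1/30}(R')^{-r}\big)\mathtt t(R')+N^{-A}\lesssim N^{-1}\mathtt t(R')+N^{-A},
$$
because $M=2p+4$ and $r\geq4p$. We apply this inequality $A$ times, starting from $R'=N^{1/2}$. Since $10^AN^{5/8}\leq N^{3/4}$, we get $\mathtt t(N^{3/4})\lesssim_AN^{-A}$.

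Finally, \eqref{Fder} and the bound \eqref{lowhigh} with $R'=N^{3/4}$ and $R=N$ give
$$
\|\Pi_N^\perp F(u)\|_0\lesssim_sN^{2+s_0-s/4}+\lambda^{1/60}\mathtt t(N^{3/4}).
$$
As $A$ and $s$ are arbitrary, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:iter}}\label{sec:proof}

In this section $\pa^i$ stands for any derivative of order $i$ in $(\theta,E)$, and $\|\cdot\|$ is the supremum of $\|\cdot\|_0$. A {\it cell} at scale $N$ is an interval $\Lambda\subset\Lambda_0$ with $\frac12\lambda^{-4}\leq|\Lambda|\leq\lambda^{-4}$.

\begin{defn}{\bf (Regular family)}
An admissible family $u$ at scale $N$, defined on a cell $\Lambda$, is {\it regular} if it has margin $3/N$ and if, for all $E\in\Lambda$, it solves \eqref{gal} and satisfies $\|\cL_N(u)^{-1}\|\leq\lambda$.
\end{defn}

Every smooth family of periodic solutions of \eqref{gal} with $\|\cL_N(u)^{-1}\|\leq\lambda$ satisfies
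\begin{equation}\label{poly}
\|\pa^iu\|\lesssim_i\lambda^{3i},\qquad i\geq0 .
\end{equation}
Indeed, put $U:=(\theta,u,E)$. We claim that $\|\pa^iU\|\lesssim_i\lambda^{3i-3/2}$ for $i\geq1$. For $i=1$, differentiating \eqref{gal} gives the bound $\lambda^{1+1/60}$. For $i\geq2$, the function $\cL_N(u)\pa^iu$ is a sum of terms $\Pi_N\di^lF[\pa^{i_1}U,\dots,\pa^{i_l}U]$ with $l\geq2$ and $i_1+\dots+i_l=i$. By induction and \eqref{Fder}, they are $O(\lambda^{l/60+3i-3l/2})=O(\lambda^{3i-5/2})$, which proves the claim.

For an integer $l\geq r$ we set $A_l:=10l+10$. In the next two lemmas the implicit constants may depend on $l$, and the threshold for $N$ does not depend on $\e$.

\begin{lem}\label{lem:corr}{\bf (Correction)}
Let $l\geq r$, and let $N$ be a scale which is large in terms of $l$. Let $\tilde u$ be admissible for $\sigma$, with margin $4/N$, on an interval $\Lambda$ of length at most $\e$ which is divided into cells. Assume that
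\begin{equation}\label{approx}
\|\pa^i\tilde u\|\lesssim_i\lambda^i\quad\forall\,i,\qquad\|\pa_\theta\tilde u-\Pi_NF(\theta,\tilde u,E)\|\leq\lambda^{-A_l}.
\end{equation}
Then on each cell, except for cells of total length $O(N^{10}/\lambda)$, there is a regular family $u$ for $\sigma$ with $|u-\tilde u|_l\leq1/N$.
\end{lem}
\begin{proof}
Discard the cells whose closure meets one of the intervals of Proposition \ref{prop:meas}. Their total length is $O(N^{10}/\lambda)$. On the other cells $\|\cL_N(\tilde u)^{-1}\|\leq\lambda/2$. The function $u=\tilde u+v$ solves \eqref{gal} if and only if
$$
v=\cL_N(\tilde u)^{-1}\Big\{\Pi_NF(\tilde u)-\pa_\theta\tilde u+\Pi_N\big(F(\tilde u+v)-F(\tilde u)-\di_uF(\tilde u)v\big)\Big\}.
$$
By \eqref{Fder} and \eqref{approx}, the right side is a contraction of the ball $\|v\|\leq\lambda^{1-A_l}$ of periodic functions. At the fixed point $\|\cL_N(u)^{-1}\|\leq\lambda$ by a Neumann series, and $u$ is smooth in $(\theta,E)$ by the implicit function theorem.

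By \eqref{poly} and \eqref{approx}, $\|\pa^iv\|\lesssim_i\lambda^{3i}$ for all $i$. We interpolate between $C^0$ and $C^{2i}$ on squares of side $\frac12\lambda^{-4}$, and get $\|\pa^iv\|\lesssim_i\lambda^{4i+(1-A_l)/2}$. Hence
$$
|v|_l\lesssim\e^{-1}N^l\lambda^{4l+(1-A_l)/2}\leq\lambda^{-1}.
$$
So $|v|_l\leq1/N$, and $u$ has margin $3/N$.
\end{proof}

For a scale $N$ we put $N_+:=N^6$. By \eqref{scales}, $T_+=T^6$ and $\lambda_+=\lambda^6$.

\begin{lem}\label{lem:glue}{\bf (Selection and concatenation)}
Let $l\geq r$, and let $N$ be a scale which is large in terms of $l$. Let $\Lambda$ be a cell, and let a regular family $u_\sigma$ on $\Lambda$ be given for each $\sigma$ in a set $\mathcal S\subset\{0,1\}^T$. There is $\mathcal S'\subset\mathcal S$, with $\#\mathcal S'\geq2^{-N^{3/2}}\#\mathcal S$, with the following property. For every concatenation $\sigma^1\sigma^2\cdots\sigma^{T_+/T}$ of words of $\mathcal S'$ there is a family $\tilde u$ on $\Lambda$ which is admissible for it at scale $N_+$ with margin $2/N$, satisfies \eqref{approx} at scale $N_+$, and obeys
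\begin{equation}\label{close}
|\tilde u-u_{\sigma^j}|_l\leq1/N\qquad\text{on the block }(j-1)TL\leq\theta\leq jTL .
\end{equation}
\end{lem}
\begin{proof}
Let $A:=6A_l+10$ and fix $E_0\in\Lambda$. Divide $V_N$ into cubes of side $\lambda^{-A-1}$. Call two words equivalent if each derivative $\pa^iu_\sigma(0,E_0)$ with $i<A$ lies in the same cube for both. By \eqref{poly}, the number of classes is at most
$$
(C\lambda^{4A+1})^{4NA^2}=2^{O(N\log N)}\leq2^{N^{3/2}}.
$$
Let $\mathcal S'$ be a largest class. For $\sigma,\sigma'\in\mathcal S'$, Taylor's formula and \eqref{poly} give
\begin{equation}\label{match}
\|\pa^i(u_\sigma-u_{\sigma'})\|\lesssim_i\lambda^{4i-A}\qquad\text{on }[-\lambda^{-4},\lambda^{-4}]\times\Lambda
\end{equation}
for $i<A$. For $i\geq A$ this follows from \eqref{poly} alone. By periodicity, \eqref{match} holds near every multiple of $TL$.

Let $\chi_1$ be a smooth function equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-\frac12,\infty)$. On the $j$-th block, with $j$ taken modulo $T_+/T$, define
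$$
\tilde u:=u_{\sigma^j}+\chi_1\big(\lambda^4(\theta-jTL)\big)\,(u_{\sigma^{j+1}}-u_{\sigma^j}).
$$
This function is smooth and $T_+L$-periodic. By \eqref{match}, $\|\pa^i(\tilde u-u_{\sigma^j})\|\lesssim_i\lambda^{4i-A}$ on the $j$-th block. This gives \eqref{close} and, with \eqref{poly}, the first bound in \eqref{approx}. On that block, the function $\fa$ of the concatenated word coincides with $\fa_{\sigma^j}$. So $\tilde u$ is admissible with margin $3/N-1/N$.

Finally, $\pa_\theta u_{\sigma^j}-\Pi_{N_+}F(u_{\sigma^j})=-\Pi_{N_+}\Pi_N^\perp F(u_{\sigma^j})$ is $O(\lambda^{-A})$ by Proposition \ref{prop:tail}. Together with \eqref{Fder}, this yields
$$
\|\pa_\theta\tilde u-\Pi_{N_+}F(\tilde u)\|\leq C\lambda^{4-A}\leq\lambda_+^{-A_l}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iter}]
For each $n$ we construct a family $\mathcal F_n$ of disjoint half-open cells at scale $N_n$. For each $\Lambda\in\mathcal F_n$ we construct a set $\Sigma_n(\Lambda)\subset\{0,1\}^{T_n}$, and a regular family on $\Lambda$ for each of its words. These sets satisfy $\log_2\#\Sigma_n(\Lambda)\geq h_nT_n$, where
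$$
h_0:=1-T_0^{-1},\qquad h_{n+1}:=h_n-N_n^{-1/2}-T_{n+1}^{-1}.
$$
For small $\e$ we have $h_n\geq1-3\sqrt\e$ for all $n$. Let $l_n$ be the largest $l\in[r,r+n]$ for which Lemmata \ref{lem:corr} and \ref{lem:glue} apply at all scales $N\geq N_n$. It exists if $\e$ is small, and $l_n\to\infty$. We write $\lambda_n:=N_n^p$.

{\sc The step $n=0$.} Divide $\Lambda_0$ into intervals of length between $\e/2$ and $\e$, and divide these into cells. For $\sigma\in\{0,1\}^{T_0}$ let $\tilde u:=\Pi_{N_0}u_\sigma^A$, where $u_\sigma^A$ is given by Lemma \ref{lem:formal} with $A=pA_r+1$. All the norms $|u_\sigma^A|_l$ are bounded, so the projection changes $u_\sigma^A$ by less than any power of $\e$. Therefore $\tilde u$ satisfies \eqref{approx} with $l=r$, and it is admissible with margin $\delta\geq4/N_0$.

By Lemma \ref{lem:corr}, each word has a regular family on all the cells outside a set of relative measure $O(N_0^{11}/\lambda_0)$. By Chebyshev's inequality, the cells on which more than half of the words fail have relative measure at most $1/N_0$. The other cells form $\mathcal F_0$, and $\Sigma_0(\Lambda)$ is the set of words which succeed on $\Lambda$.

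{\sc The iterative step.} Let $\Lambda\in\mathcal F_n$. Apply Lemma \ref{lem:glue} with $\mathcal S=\Sigma_n(\Lambda)$ and $l=l_n$. It gives at least $2^{(h_n-N_n^{-1/2})T_{n+1}}$ words of length $T_{n+1}$. Each has an approximate solution with margin $2/N_n\geq4/N_{n+1}$. Divide $\Lambda$ into cells at scale $N_{n+1}$ and apply Lemma \ref{lem:corr}. For each word, the failing cells have relative measure in $\Lambda$ at most
$$
CN_{n+1}^{10}\lambda_{n+1}^{-1}\lambda_n^4=CN_n^{60}\lambda_n^{-2}\leq C\lambda_n^{-1}.
$$
So the cells on which more than half of the words fail have relative measure at most $1/N_n$. We put each other cell $\Lambda'$ in $\mathcal F_{n+1}$, and let $\Sigma_{n+1}(\Lambda')$ be the set of words which succeed on it. Then $\log_2\#\Sigma_{n+1}(\Lambda')\geq h_{n+1}T_{n+1}$.

{\sc Conclusion.} Let $\cG:=\bigcap_n\bigcup_{\Lambda\in\mathcal F_n}\Lambda$. Then $|\Lambda_0\setminus\cG|\lesssim\sum_nN_n^{-1}\lesssim\e$. Each $E\in\cG$ lies in a nested sequence of cells, whose words and regular families satisfy items 1 and 2.

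By \eqref{close} and Lemma \ref{lem:corr}, a family at level $n+1$ lies, on each block, within $2/N_n$ of a family at level $n$ in the norm $|\cdot|_{l_n}$. Fix $l$. The finitely many levels up to the first $n$ with $l_n\geq l$ are bounded in $|\cdot|_l$ by \eqref{poly}. At the later levels the increments $2/N_n$ are summable. This proves item 3.
\end{proof}

\begin{footnotesize}
\begin{thebibliography}{99}
\bibitem{AB} Alazard T., Baldi P., {\it Gravity capillary standing water waves}. Arch. Ration. Mech. Anal. 217, 741--830, 2015.
\bibitem{BBHM} Baldi P., Berti M., Haus E., Montalto R., {\it Time quasi-periodic gravity water waves in finite depth}. Invent. Math. 214, 739--911, 2018.
\bibitem{BGGH} Baldi P., Giuliani F., Guardia M., Haus E., {\it Effective chaos for the Kirchhoff equation on tori}. arXiv:2303.00688.
\bibitem{Be} Berti M., {\it Long time dynamics of space periodic water waves}. arXiv:2512.22115.
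\bibitem{BB} Berti M., Bolle P., {\it Quasi-periodic solutions with Sobolev regularity of NLS on $\T^d$ with a multiplicative potential}. J. Eur. Math. Soc. 15, 229--286, 2013.
\bibitem{BC} Berti M., Carminati C., {\it Chaotic dynamics for perturbations of infinite-dimensional Hamiltonian systems}. Nonlinear Anal. 48, 481--504, 2002.
\bibitem{BFM} Berti M., Franzoi L., Maspero A., {\it Traveling quasi-periodic water waves with constant vorticity}. Arch. Ration. Mech. Anal. 240, 99--202, 2021.
\bibitem{BFM2} Berti M., Franzoi L., Maspero A., {\it Pure gravity traveling quasi-periodic water waves with constant vorticity}. Comm. Pure Appl. Math. 77, 990--1064, 2024.
\bibitem{BM} Berti M., Montalto R., {\it Quasi-periodic standing wave solutions of gravity-capillary water waves}. Mem. Amer. Math. Soc. 263, no. 1273, 2020.
\bibitem{BGT} Buffoni B., Groves M.D., Toland J.F., {\it A plethora of solitary gravity-capillary water waves with nearly critical Bond and Froude numbers}. Philos. Trans. Roy. Soc. London A 354, 575--607, 1996.
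\bibitem{CS} Craig W., Sulem C., {\it Numerical simulation of gravity waves}. J. Comput. Phys. 108, 73--83, 1993.
\bibitem{FeG} Fe\v ckan M., Gruendler J., {\it The existence of chaos in infinite dimensional non-resonant systems}. Dyn. Partial Differ. Equ. 5, 185--209, 2008.
\bibitem{FG} Feola R., Giuliani F., {\it Quasi-periodic traveling waves on an infinitely deep perfect fluid under gravity}. Mem. Amer. Math. Soc. 295, no. 1471, 2024.
\bibitem{FMT} Feola R., Montalto R., Terracina S., {\it Time quasi-periodic three-dimensional traveling gravity water waves}. arXiv:2509.10318.
\bibitem{GGMP} Giuliani F., Guardia M., Martin P., Pasquali S., {\it Chaotic-like transfers of energy in Hamiltonian PDEs}. Comm. Math. Phys. 384, 1227--1290, 2021.
\bibitem{Gr} Grillenberger C., {\it Constructions of strictly ergodic systems I. Given entropy}. Z. Wahrsch. Verw. Gebiete 25, 323--334, 1973.
\bibitem{GH} Guckenheimer J., Holmes P., {\it Nonlinear oscillations, dynamical systems, and bifurcations of vector fields}. Springer, 1983.
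\bibitem{HK} Hahn F., Katznelson Y., {\it On the entropy of uniquely ergodic transformations}. Trans. Amer. Math. Soc. 126, 335--360, 1967.
\bibitem{Ho} Holmes P., {\it Chaotic motions in a weakly nonlinear model for surface waves}. J. Fluid Mech. 162, 365--388, 1986.
\bibitem{HM} Holmes P., Marsden J., {\it A partial differential equation with infinitely many periodic orbits: chaotic oscillations of a forced beam}. Arch. Ration. Mech. Anal. 76, 135--165, 1981.
\bibitem{IPT} Iooss G., Plotnikov P., Toland J., {\it Standing waves on an infinitely deep perfect fluid under gravity}. Arch. Ration. Mech. Anal. 177, 367--478, 2005.
\bibitem{Ka} Katok A., {\it Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}. Publ. Math. IH\'ES 51, 137--173, 1980.
\bibitem{La} Lannes D., {\it Well-posedness of the water-waves equations}. J. Amer. Math. Soc. 18, 605--654, 2005.
\bibitem{McG} McGoldrick L.F., {\it On Wilton's ripples: a special case of resonant interactions}. J. Fluid Mech. 42, 193--200, 1970.
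\bibitem{Pa} Palmer K.J., {\it Exponential dichotomies and transversal homoclinic points}. J. Differential Equations 55, 225--256, 1984.
\bibitem{SMT} Sammarco P., Mei C.C., Trulsen K., {\it Nonlinear resonance of free surface waves in a current over a sinusoidal bottom: a numerical study}. J. Fluid Mech. 279, 377--405, 1994.
\bibitem{To} Torres de Lizaur F., {\it Chaos in the incompressible Euler equation on manifolds of high dimension}. Invent. Math. 228, 687--715, 2022.
\bibitem{TM} Trulsen K., Mei C.C., {\it Modulation of three resonating gravity-capillary waves by a long gravity wave}. J. Fluid Mech. 290, 345--376, 1995.
\bibitem{We} Wegner F., {\it Bounds on the density of states in disordered systems}. Z. Phys. B 44, 9--15, 1981.
\bibitem{Wi} Wilton J.R., {\it On ripples}. Phil. Mag. 29, 688--700, 1915.
\bibitem{Za} Zakharov V.E., {\it Stability of periodic waves of finite amplitude on the surface of a deep fluid}. J. Appl. Mech. Tech. Phys. 9, 190--194, 1968.
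\bibitem{Zu} Zufiria J.A., {\it Oscillatory spatially periodic weakly nonlinear gravity waves on deep water}. J. Fluid Mech. 191, 341--372, 1988.
\bibitem{Zw} Zworski M., {\it Semiclassical analysis}. Grad. Stud. Math. 138, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{footnotesize}

\end{document}
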